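\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\1}{{\bf 1}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Zpos{\Z_{\geq0}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\CC{\mathcal{C}}
\newcommand\DD{\mathcal{D}}
\newcommand\YY{\mathcal{Y}}
\newcommand\sym{{\rm sym}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
\textbf{\Large Classification of unitary conformal field theories\\ of central charge one}
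\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 3ex
\noindent
\begin{small}
\textbf{Abstract:}
The free boson on a circle, its $\Z_2$-orbifold and three exceptional orbifolds are unitary conformal field theories of central charge one.
We prove, without assuming rationality, that there is no other such theory with discrete spectrum.
We also prove that no strongly rational vertex operator algebra has effective central charge in the interval $(1,41/40]$.
\end{small}

\section{Introduction}
A free boson on a circle is a unitary conformal field theory of central charge one, and so is its orbifold by the reflection of the circle.
Ginsparg \cite{Gin} found three further theories by taking orbifolds of the self-dual circle by $A_4$, $S_4$ and $A_5$.
It has been conjectured since then that there are no others with discrete spectrum (see also \cite{DVV}).
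In this paper we prove the conjecture.
We assume neither rationality nor anything else about the chiral algebra.

For $R>0$ and $q=e^{2\pi i\tau}$, set
\[
Z_R(\tau)=Z_{1/R}(\tau)=\frac{1}{|\eta(\tau)|^2}\sum_{a,b\in\Z}q^{(a/R+bR)^2/4}\,\bar q^{(a/R-bR)^2/4}.
\]
The partition functions of the circle, orbifold and exceptional theories are
\begin{align}
&Z_R&&(R\geq1),\label{circle}\\
&\tfrac12(Z_R+2Z_2-Z_1)&&(R>1),\label{orbifold}\\
&\tfrac12(Z_n+Z_3+Z_2-Z_1)&&(n=3,4,5).\label{exceptional}
\end{align}
By a \textit{theory} we mean a unitary full field algebra of central charges $(1,1)$ with a unique vacuum and a convergent, modular invariant partition function (Definition \ref{deftheory}).
Our main result, Theorem \ref{main}, says that \textit{the partition function of any theory is one of \eqref{circle}--\eqref{exceptional}, and it determines the theory up to isomorphism}.

The rational part of this problem has a long history.
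Kiritsis \cite{Ki} obtained the list of partition functions of rational theories by means of the Serre--Stark theorem \cite{SS}.
The chiral algebras of the rational theories in the list are the rank one lattice vertex operator algebras $V_L$, their fixed point subalgebras $V_L^+$, and $V_{A_1}^H$ for $H=A_4,S_4,A_5$, where $A_1$ is the root lattice.
The rationality of $V_L^+$ was proved by Abe \cite{A2}, who gave this classification as one of his motivations.
The last case $V_{A_1}^{A_5}$ was settled recently in \cite{X1}, and arbitrary finite orbifolds in \cite{R}.
The strongly rational vertex operator algebras with central charge and effective central charge one are classified in \cite{GR}, \cite{CGG} and \cite{X2}.

However, the theories \eqref{circle} and \eqref{orbifold} are irrational unless $R^2\in\Q$.
A classification of chiral algebras does not decide which irrational theories exist.
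For example, it does not exclude a theory whose only holomorphic fields are the Virasoro descendants of the vacuum.
Such a theory would have infinitely many primary fields, and the Serre--Stark theorem says nothing about its partition function.
As far as we know, the irrational case has remained open.

The proof runs as follows.
We write $|\eta|^2Z$ as the integral of a Gaussian against an atomic measure $\mu$ on the plane.
Modular invariance means that $\mu$ is its own Fourier transform, and the masses of $\mu$ lie in $\frac14\Z$.
In place of the Serre--Stark theorem we use Cohen's idempotent theorem \cite{Co}, in the way it was applied to discrete measures by Meyer \cite{Me} and Kolountzakis \cite{Kol}.
This requires the total variation of $\mu$ to grow at most quadratically.
That would be automatic for a positive measure, but the Virasoro null vectors give $\mu$ negative masses on a grid of lines.
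So we apply Cohen's theorem twice.
We first apply it to a finite difference of $\mu$ whose Fourier transform vanishes on the grid, and deduce the required bound.
The second application shows that $\mu$ is a finite combination of Dirac combs.
An arithmetic argument then makes $Z$ a finite combination of the $Z_R$, and positivity gives the list as in \cite{Ki}.
To recover the operator products, we use the fusion rules for $M(1)^+$ determined in \cite{A1}, and tensor categories in the exceptional cases.

We also show that the value one is isolated from above in the rational case, although the minimal models accumulate to it from below.
Namely, \textit{no strongly rational vertex operator algebra has effective central charge $\tilde c$ with $1<\tilde c\leq41/40$} (Theorem \ref{gap}).
The reason is that a congruence modular form of weight $1/2$ whose poles are all very small must be holomorphic.
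We derive this from the spectral gap in weight $1/2$, which goes back to Goldfeld and Sarnak \cite{GS}.
The argument is in the spirit of the spectral bounds for the gonality of modular curves (see \cite{Ab}).

In Section \ref{Prel} we fix the definitions and recall the representation theory of $M(1)^+$.
The measure $\mu$ is studied in Section \ref{measure}, and the partition functions are classified in Section \ref{partition}.
These two sections use only the modular invariance and the multiplicities of the spectrum.
Sections \ref{lines} and \ref{points} determine the theories themselves.
Section \ref{near} treats effective central charges close to one, and an integral needed there is evaluated in the Appendix.

\section{Preliminaries}\label{Prel}
We use conformal full field algebras in the sense of \cite{HK}; see also \cite{Mo}, and \cite{AMT} for unitarity.
Such an algebra is a vector space $F=\bigoplus F_{h,\bar h}$, graded by pairs of real numbers with $h-\bar h\in\Z$.
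It has a vacuum $\1$, two Virasoro elements with commuting modes $L(n)$ and $\bar L(n)$, and vertex operators $Y(a,z)$ which are real analytic in $z\in\C^\times$.
They satisfy
\begin{align}
Y(a,z_1)Y(b,z_2)&=Y(Y(a,z_1-z_2)b,z_2)\quad(|z_1|>|z_2|>|z_1-z_2|>0),\label{assoc}\\
Y(a,z)b&=e^{zL(-1)+\bar z\bar L(-1)}Y(b,-z)a.\label{skew}
\end{align}

\begin{definition}\label{deftheory}
A \textit{theory} is a conformal full field algebra $F$ with both central charges equal to one and with the following properties.

(1) $F_{0,0}=\C\1$.

(2) $F$ has an invariant symmetric bilinear form $(\,\cdot\,,\cdot\,)$ and an antilinear automorphism $\phi$ of order two such that $(\phi\,\cdot\,,\cdot\,)$ is a positive definite Hermitian form.

(3) The series $Z(\tau)=\sum\dim F_{h,\bar h}\,q^{h-1/24}\bar q^{\bar h-1/24}$ converges absolutely on the upper half plane $\HH$, and $Z(-1/\tau)=Z(\tau)$.
\end{definition}

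The \textit{chiral algebras} $V=\bigoplus_nF_{n,0}$ and $\bar V=\bigoplus_nF_{0,n}$ of a theory are simple unitary vertex operator algebras, and $F$ is a $V\otimes\bar V$-module.
The restriction of $Y$ to $z>0$ determines $Y$ and is an intertwining operator.
By unitarity, $F$ is completely reducible over any $\phi$-stable subalgebra of $V\otimes\bar V$ containing both Virasoro elements.

For $x\geq0$, the irreducible Virasoro module $L(1,x^2/4)$ has the character $\chi_x$ given by
\[
\eta\chi_x=\begin{cases}q^{x^2/4}&\hbox{if $x\notin\Z$},\\ q^{x^2/4}-q^{(x+2)^2/4}&\hbox{if $x\in\Z$}.\end{cases}
\]
Hence the multiplicities $N(x,y)$ of $L(1,x^2/4)\otimes L(1,y^2/4)$ in a theory form a spectrum in the following sense.

\begin{definition}
A \textit{spectrum} is a function $N:[0,\infty)^2\to\Zpos$ such that $N(0,0)=1$, that $N(x,y)=0$ unless $x^2-y^2\in4\Z$, and that
\[
Z(\tau)=\sum_{x,y}N(x,y)\chi_x(\tau)\overline{\chi_y(\tau)}
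\]
converges absolutely on $\HH$ and satisfies $Z(-1/\tau)=Z(\tau)$.
\end{definition}

We next fix some notation on the plane.
For $v=(x,y)$ and $v'=(x',y')$ we set
\[
Q(v)=\tfrac14(x^2-y^2),\qquad B(v,v')=\tfrac12(xx'-yy'),\qquad dv=\tfrac12dx\,dy.
\]
The Fourier transform is $\hat f(w)=\int f(v)e^{-2\pi iB(v,w)}dv$.
We also use the null coordinates $[s,t]:=(s+t,s-t)$, in which $Q=st$ and $dv=ds\,dt$.
A \textit{lattice} is a discrete subgroup of $\R^2$ of rank two, and $L^*$ denotes the dual of $L$ with respect to $B$.
The even unimodular lattices are
\[
\Lambda_R=\{\,[a/R,bR]\,|\,a,b\in\Z\,\}\qquad(R>0).
\]
We write $\delta_C$ for the counting measure of a set $C$, and $\delta_C^{\sym}$ for its average under the sign changes of $x$ and $y$.
Set $\square_X=[-X,X]^2$.
We call a set \textit{thin} if it has $O(X)$ points in $\square_X$ as $X\to\infty$.
For example, two cosets of incommensurable lattices have thin intersection.

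\begin{lemma}\label{thin}
If a real polynomial in two variables has an irrational coefficient, then the set of points of $\Z^2$ at which it takes a rational value is thin.
\end{lemma}
\begin{proof}
Choose a $\Q$-linear map $\R\to\Q$ which kills $1$ but not that coefficient, and apply it to all the coefficients.
We get a nonzero polynomial which vanishes on the set.
\end{proof}

We finally recall the free boson.
Let $M(1)$ be the rank one Heisenberg vertex operator algebra, and let $M(1,x)$ be its Fock module, normalized to have lowest weight $x^2/4$.
By \cite{DN}, the irreducible $M(1)^+$-modules are $M(1)^\pm$, $M(1,x)\cong M(1,-x)$ for $x\neq0$, and $M(1)(\theta)^\pm$.
We call the last two \textit{twisted} and the others \textit{untwisted}.
The weights of $M(1)(\theta)^+$ and $M(1)(\theta)^-$ lie in $1/16+\Z$ and $9/16+\Z$ respectively, and the character of their sum $M(1)(\theta)$ is $\sum_{x\in1/2+\Zpos}\chi_x$.
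The algebra $M(1)^+$ is generated by the Virasoro element and a primary vector of weight $4$ (\cite{DG}).

Set $M_v=M(1,x)\otimes M(1,y)$ for $v=(x,y)\in\R^2$, $M=M_0$ and $M^\theta=M(1)(\theta)\otimes M(1)(\theta)$.
Let $G$ be either the trivial group or the group $\{\pm1\}^2$ of sign changes.
It acts on $\R^2$, on $\bigoplus_vM_v$ and on $M^\theta$.
For an $\R^2$-graded vector space $\Omega$ with a compatible $G$-action and for a $G$-module $\Xi$, we have $M^G$-modules
\[
M[\Omega]=\Big(\bigoplus_vM_v\otimes\Omega_v\Big)^G,\qquad M^\theta[\Xi]=(M^\theta\otimes\Xi)^G,
\]
where the second is considered only for $G\neq1$.
A direct sum of irreducible $M^G$-modules with nonnegative weights in both factors has the first form if both factors are always untwisted, and the second form if both are always twisted.

Let $\YY$ be the standard free field vertex operator of type $M_v\times M_w\to M_{v+w}$, and $\YY^\theta$ the one of type $M_v\times M^\theta\to M^\theta$ (see \cite{FLM}).
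They are $G$-equivariant and satisfy \eqref{assoc} for positive $z_1,z_2$.
The fusion rules for $M(1)$ and $M(1)^+$, together with their multiplicativity for tensor products, can be stated as follows.

\begin{theorem}\label{fusion}{\rm(\cite{A1}, \cite{ADL})}
Every intertwining operator for $M^G$ of type $M[\Omega^1]\times M[\Omega^2]\to M[\Omega^3]$ is $\YY\otimes f$ for a unique graded $G$-map $f:\Omega^1\otimes\Omega^2\to\Omega^3$.
Every one of type $M[\Omega]\times M^\theta[\Xi^1]\to M^\theta[\Xi^2]$ is $\YY^\theta\otimes f$ for a unique $G$-map $f:\Omega\otimes\Xi^1\to\Xi^2$.
A fusion rule is zero if, in one of the two tensor factors, an odd number of the three modules are twisted.
\end{theorem}

\section{The measure $\mu$}\label{measure}
In this section and the next we fix a spectrum $N$.
We attach a measure to it and prove that this measure is a finite combination of Dirac combs.

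For $x\geq0$, define a measure on $\R$ by
\[
\kappa_x=\begin{cases}\frac12(\delta_x+\delta_{-x})&\hbox{if $x\notin\Z$},\\
\frac12(\delta_x+\delta_{-x}-\delta_{x+2}-\delta_{-x-2})&\hbox{if $x\in\Z$},\end{cases}
\]
and set
\[
\mu=\sum_{x,y}N(x,y)\,\kappa_x\otimes\kappa_y,\qquad m(v)=\mu(\{v\}).
\]
For $0<q<1$ we have
\begin{align}\label{charbound}
(1-q)q^{x^2/4}\leq\eta\chi_x\leq q^{x^2/4}.
\end{align}
Therefore $\sum N(x,y)e^{-\beta(x^2+y^2)}$ is finite for every $\beta>0$, and $\mu$ has locally finite support.
The function $m$ is even in each variable, takes values in $\frac14\Z$, and vanishes unless $Q(v)\in\Z$.
It is nonnegative off the \textit{grid} $(\Z\times\R)\cup(\R\times\Z)$.
For $j,k\in\Zpos$, telescoping gives
\begin{align}\label{telescope}
N(2j,2k)=\sum_{|a|\leq j,\ |b|\leq k}m(2a,2b).
\end{align}

The function
\[
\Theta(\tau,\sigma)=\int e^{\pi i(\tau x^2+\sigma y^2)/2}d\mu=\sum_{x,y}N(x,y)\,(\eta\chi_x)(\tau)\,(\eta\chi_y)(\sigma)
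\]
is holomorphic on $\HH^2$, and $\Theta(\tau,-\bar\tau)=|\eta(\tau)|^2Z(\tau)$.
A holomorphic function on $\HH^2$ is determined by its values at $\sigma=-\bar\tau$.
Hence
\begin{align}\label{modular}
\Theta(-1/\tau,-1/\sigma)=\sqrt{\tau/i}\,\sqrt{\sigma/i}\;\Theta(\tau,\sigma).
\end{align}

\begin{lemma}\label{growth}
(1) $|\mu|(\square_X)=O(X^6)$.

(2) The part of $|\mu|$ off the grid has mass $O(X^2)$ in $\square_X$.

(3) The sum of $|m(0,y)|+|m(1,y)|$ over all $y\notin\Z$ with $|y|\leq X$ is $O(X)$.
The same holds with the two variables exchanged.

(4) $\hat\mu=\mu$, and $\mu$ is determined by $Z$.
\end{lemma}
\begin{proof}
By \eqref{modular} and \eqref{charbound}, for $X_1,X_2\geq1$ we have
\[
\Theta(i/X_1^2,i/X_2^2)=X_1X_2\,\Theta(iX_1^2,iX_2^2)=O(X_1X_2).
\]
The left side is a sum of nonnegative terms indexed by the support of $N$.
For $x\leq X$, the number $(\eta\chi_x)(i/X^2)$ is at least $e^{-\pi/2}$ if $x\notin\Z$, and is always at least a positive constant times $X^{-2}$.
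Taking $X_1=X_2=X$ gives (1) and (2), and taking $\{X_1,X_2\}=\{1,X\}$ gives (3).

By (1), $\mu$ is a tempered distribution.
Identity \eqref{modular} says that $\mu$ and $\hat\mu$ agree on all the Gaussians $e^{\pi i(\tau x^2+\sigma y^2)/2}$.
Differentiating at $\tau=\sigma=i$, we see that they agree on the Hermite functions which are even in each variable.
Both vanish on the other Hermite functions.
Since the Hermite functions span a dense subspace of the Schwartz space, $\hat\mu=\mu$.
The same argument shows that $\Theta$ determines $\mu$.
\end{proof}

We recall Cohen's theorem \cite{Co}.
If an integer valued function on a discrete abelian group is the Fourier--Stieltjes transform of a finite measure on the dual group, then it is a finite linear combination of indicator functions of cosets of subgroups.
The following consequence is essentially contained in \cite{Me} and \cite{Kol}.
We include a proof of the form that we need.

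\begin{proposition}\label{cohen}
Let $\lambda$ be a measure on $\R^2$ with locally finite support and masses in $\frac14\Z$, such that $|\lambda|(\square_X)$ grows at most polynomially.
Suppose that $\hat\lambda$ is an atomic measure with $|\hat\lambda|(\square_X)=O(X^2)$.
Then $\lambda$ is a finite linear combination of measures $\delta_C$ with $C$ a coset of a lattice.
\end{proposition}
\begin{proof}
Take $\varphi\in C_c^\infty(\R^2)$ with $\varphi(0)=1$.
The function $f(w)=\lambda(\{w\})$ is the pointwise limit, as $X\to\infty$, of
\[
\int\varphi(X(w-v))\,d\lambda(v)=\int e^{2\pi iB(w,u)}X^{-2}\hat\varphi(u/X)\,d\hat\lambda(u).
\]
The measures $X^{-2}\hat\varphi(u/X)\,d\hat\lambda(u)$ have bounded total variation.
So they have a weak$^*$ limit point on the Bohr compactification of $\R^2$, and $f$ is its Fourier--Stieltjes transform.
We apply Cohen's theorem to $4f$, and replace commensurable subgroups by their intersection.
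This gives a finite sum $f=\sum_Hf_H$, where the subgroups $H$ are pairwise incommensurable and $f_H$ is a nonzero finite combination of indicator functions of cosets of $H$.

Suppose that some $H$ is not discrete.
Among such subgroups choose one which is maximal for inclusion up to finite index.
Then $H\cap H'$ has infinite index in $H$ for every other $H'$.
Let $n$ be the total number of cosets occurring in the other $f_{H'}$.
A group is not a finite union of cosets of subgroups of infinite index.
Hence there are $h_0,\ldots,h_n\in H$ which are pairwise incongruent modulo each $H'$.
Let $C$ be a coset of $H$ on which $f_H\neq0$.
For each $v\in C$, one of the points $v+h_i$ avoids all the $n$ cosets, and so lies in $\supp\lambda$.
Thus $C$ is covered by finitely many translates of a locally finite set, which is a contradiction.

Therefore all the $H$ are discrete.
Let $\lambda'$ be the contribution to $\lambda$ of those of rank less than two.
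By Poisson summation, $\hat\lambda'$ is a measure without atoms, and $\hat\lambda-\hat\lambda'$ is atomic.
Since $\hat\lambda$ is atomic, $\lambda'=0$.
\end{proof}

Lemma \ref{growth} (1) is too weak to apply this to $\mu$.
The next proposition supplies the missing bound.

\begin{proposition}\label{key}
$|\mu|(\square_X)=O(X^2)$.
\end{proposition}
\begin{proof}
Let $\lambda$ be the measure with masses
\[
D(x,y)=m(x+2,y+2)-m(x+2,y)-m(x,y+2)+m(x,y).
\]
By Lemma \ref{growth} (4), $\hat\lambda=(e^{2\pi ix}-1)(e^{-2\pi iy}-1)\mu$, which vanishes on the grid.
Hence Lemma \ref{growth} (2) allows us to apply Proposition \ref{cohen}, and
\[
D=\sum_{j=1}^nc_j1_{C_j}
\]
for some cosets $C_j$ of lattices.
We use this to bound $|\mu|$ on the grid.

We first consider the points $(a,y)$ with $a\in\Z$ and $y\notin\Z$.
If $m(a,y)\neq0$, then $y$ belongs to $I=\{\,y\in\R-\Z\,|\,y^2\in\Z\,\}$.
An element $y\in I$ is irrational, so $(y+2)^2\notin\Z$ and $m$ vanishes on $\Z\times\{y+2\}$.
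Thus
\begin{align}\label{row}
m(a,y)-m(a+2,y)=D(a,y)\qquad(a\in\Z,\ y\in I).
\end{align}
Fix $y\in I$ and $a_0\in\{0,1\}$.
The set of $a\in a_0+2\Z$ with $(a,y)\in C_j$ is empty, a point, or a two-sided arithmetic progression.
Summing \eqref{row}, we find a constant $\gamma$ such that
\begin{align}\label{rowbound}
|m(a,y)-m(a_0,y)-\gamma(a-a_0)|\leq\sum_j|c_j|\qquad(a\in a_0+2\Z).
\end{align}
Since $m(a,y)$ is even in $a$, we must have $\gamma=0$.

We claim that the points of $C_j\cap(\Z\times I)\cap\square_X$ have only $O(X)$ different second coordinates.
The set $C_j\cap(\Z\times\R)$ is thin unless it is a coset of a lattice.
In that case its second coordinates are $y=y_0+k_1y_1+k_2y_2$ with $(k_1,k_2)\in\Z^2$.
If the polynomial $y^2$ in $k_1,k_2$ has an irrational coefficient, the claim follows from Lemma \ref{thin}.
Otherwise $y_1^2$, $y_1y_2$ and $y_2^2$ are rational.
Then $y_1$ and $y_2$ are linearly dependent over $\Q$, and $y$ runs through an arithmetic progression.
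This proves the claim.

By the claim and \eqref{row}, for all but $O(X)$ values of $y\in I\cap[-X,X]$, we have $m(a,y)=m(a_0,y)$ whenever $|a|\leq X$ and $a\equiv a_0\pmod 2$.
For the remaining values we use \eqref{rowbound}.
With Lemma \ref{growth} (3) we get
\[
\sum_{(a,y)\in(\Z\times I)\cap\square_X}|m(a,y)|\leq(2X+1)\cdot O(X)=O(X^2).
\]
The same argument applies to $I\times\Z$.
Together with Lemma \ref{growth} (2), this shows that $|\mu|(\square_X-\Z^2)=O(X^2)$.

It remains to treat $\Z^2$.
Take a smooth function $\varphi$ supported in $(-1/2,1/2)^2$ with $|\varphi|\leq\varphi(0)=1$.
Since $\hat\mu=\mu$, the integral $\int\varphi(w-v)\,d\mu(v)$ is bounded in absolute value by $\int|\hat\varphi|\,d|\mu|$, which is finite and independent of $w$.
Therefore, for $w\in\Z^2$,
\[
|m(w)|\leq O(1)+|\mu|\big((w+(-1/2,1/2)^2)-\Z^2\big).
\]
Summing over $w\in\Z^2\cap\square_X$ completes the proof.
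\end{proof}

Combining Propositions \ref{cohen} and \ref{key}, we obtain:
\begin{corollary}\label{comb}
The measure $\mu$ is a finite linear combination of counting measures of cosets of lattices.
\end{corollary}

\section{Classification of partition functions}\label{partition}
In this section we identify the lattices in Corollary \ref{comb} and determine $Z$.

We collect the cosets according to the $\Q$-span $E$ of their lattices, and discard the sums which cancel.
This gives a finite sum $\mu=\sum_E\mu_E$, where $\mu_E$ is nonzero, has locally finite support and is periodic under a lattice spanning $E$.
The supports of two different $\mu_E$ have thin intersection, so such a decomposition is unique.

\begin{lemma}\label{pieces}
Each $\mu_E$ is supported on a lattice contained in $E$.
Moreover $Q(E)\subset\Q$, $Q(\supp\mu_E)\subset\Z$ and $\hat\mu_E=\mu_E$.
\end{lemma}
\begin{proof}
Let $L\subset E$ be a lattice of periods and $v\in\supp\mu_E$.
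Outside a thin set, $v+L$ is contained in $\supp\mu$, where $Q$ is integral.
By Lemma \ref{thin}, the polynomial $Q(v)+B(v,w)+Q(w)$ in $w\in L$ has rational coefficients.
Thus $Q(E)\subset\Q$ and $B(v,E)\subset\Q$, which implies $v\in E$.
Now $Q$ modulo $\Z$ is periodic on $v+L$ and vanishes outside a thin set, so it vanishes everywhere on $v+L$.
By Poisson summation, $\hat\mu_E$ also has locally finite support and is periodic under a lattice spanning $E$.
The uniqueness of the decomposition gives $\hat\mu_E=\mu_E$.
\end{proof}

\begin{lemma}\label{isotropic}
Each $E$ contains a nonzero vector $v$ with $Q(v)=0$.
\end{lemma}
\begin{proof}
Otherwise $E$ can be identified with a real quadratic field $K$ so that $Q$ is a rational multiple of the norm.
Let $p$ be a prime ramified in $K$.
The $p$-adic order of the norm is a valuation of $K$, so the vectors on which $Q$ is $p$-integral form a group.
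Hence $Q$ is $p$-integral on the lattice $L$ generated by $\supp\mu_E$.
On the other hand, $\mu_E=\hat\mu_E$ is periodic under $L^*$, so $L^*\subset L$.

Write $Q=ak_1^2+bk_1k_2+ck_2^2$ in a basis of $L$.
Then $a,b,c$ are $p$-integral and $b^2-4ac=[L:L^*]^{-1}$.
Thus $b^2-4ac$ is a $p$-adic unit, and it is congruent to $1$ modulo $4$ if $p=2$.
So $p$ is unramified in $K=\Q(\sqrt{b^2-4ac})$, which is a contradiction.
\end{proof}

\begin{proposition}\label{sum}
We have $\mu=\sum_{R>0}c_R\delta_{\Lambda_R}$, where the sum is finite and $c_R=m([1/R,R])$.
\end{proposition}
\begin{proof}
By Lemma \ref{isotropic}, $E=\{\,[s,t]\,|\,s\in r\Q,\ t\in r^{-1}\Q\,\}$ for some $r>0$.
Consider the partial Fourier transform
\[
\tilde f(s,u)=\int f([s,t])e^{-2\pi itu}dt.
\]
It sends $e^{2\pi iQ}f$ to $\tilde f(s,u-s)$, and $\hat f$ to $\tilde f(-u,s)$.
Hence Lemma \ref{pieces} shows that $\tilde\mu_E$ is invariant under the linear action of $SL_2(\Z)$.
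By Poisson summation in $t$, after replacing $r$ by a rational multiple, $\tilde\mu_E$ is a measure on $r\Z^2$ which is periodic under $rn\Z^2$ for some $n$.

Two elements of $(\Z/n\Z)^2$ are in the same $SL_2(\Z)$-orbit exactly when they have the same order.
Therefore $\tilde\mu_E$ is a linear combination of the $\delta_{rd\Z^2}$ with $d\,|\,n$.
Since the partial Fourier transform of $\delta_{\Lambda_R}$ is $R^{-1}\delta_{R^{-1}\Z^2}$, we get the finite sum.
The formula for $c_R$ holds because $[1/R,R]\in\Lambda_{R'}$ only for $R'=R$.
\end{proof}

Since $m$ is even in $y$, we have $c_R=c_{1/R}\in\frac14\Z$.
We also have $\sum_Rc_R=m(0)=1$.

\begin{lemma}\label{positive}
If $R>1$, then $c_R\geq0$.
\end{lemma}
\begin{proof}
For a prime $p$, the point $[p/R,R]$ lies in $\Lambda_{R'}$ only for $R'=R$ and $R'=R/p$.
So its mass is $c_R$ for all large $p$.
It suffices to show that it is off the grid for all large $p$.
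If not, then for a fixed sign, $p/R\pm R$ is an integer for infinitely many $p$.
Taking a difference shows that $R$ is rational, say $R=k/l$ in lowest terms.
Then $kl$ divides $pl^2\pm k^2$.
This forces $l=1$ and $k\,|\,p$ for infinitely many $p$, so $R=1$.
\end{proof}

Consequently there are $r\geq0$ and $R_1,\ldots,R_r>1$, not necessarily distinct, such that
\[
Z=\tfrac12\big(Z_{R_1}+\cdots+Z_{R_r}+(2-r)Z_1\big).
\]
The remaining enumeration is the same as in the rational case \cite{Ki}.
Set $e(R)=kl$ if $R=k/l$ in lowest terms, and $e(R)=\infty$ if $R$ is irrational.
For a nonzero integer $a$, the point $(2a,0)=[a,a]$ lies in $\Lambda_R$ if and only if $e(R)$ divides $a$.
Writing $e_i=e(R_i)\geq2$, we get from \eqref{telescope}
\begin{align}\label{chiral}
N(2j,0)=N(0,2j)=1-(r-2)j+\sum_{i=1}^r\lfloor j/e_i\rfloor\qquad(j\in\Zpos).
\end{align}

\begin{theorem}\label{spectra}
The partition function of a spectrum is either $\frac12(Z_R+Z_{R'})$ with $R,R'\geq1$, or one of \eqref{orbifold} and \eqref{exceptional}.
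The first case occurs exactly when $N(2,0)\neq0$.
\end{theorem}
\begin{proof}
Formula \eqref{chiral} gives $N(2,0)=3-r$, so $r\leq3$.
If $r\leq2$, we are in the first case.
Let $r=3$ and $e_1\leq e_2\leq e_3$.
The nonnegativity of \eqref{chiral} gives $e_1=2$ for $j=2$, and $e_2\leq3$ for $j=3$.
If $e_2=3$, it gives $e_3\leq5$ for $j=5$.
Finally, if $R>1$ and $e(R)\leq5$, then $R=e(R)$.
So $e_2=2$ leads to \eqref{orbifold}, and $e_2=3$ leads to \eqref{exceptional}.
\end{proof}

\section{Classification of theories; circle and orbifold cases}\label{lines}
From now on $F$ is a theory.
In this section we determine $F$ when its partition function is $\frac12(Z_R+Z_{R'})$, or \eqref{orbifold} with $R\neq2$.

Let $\Lambda\subset\R^2$ be a discrete subgroup with $Q(\Lambda)\subset\Z$.
Up to isomorphism, there is a unique twisted group algebra $\C\{\Lambda\}=\bigoplus_{v\in\Lambda}\C e_v$ with $e_ve_w=(-1)^{B(v,w)}e_we_v$.
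We write $F_\Lambda=\bigoplus_{v\in\Lambda}M_v\otimes e_v$ for the lattice full field algebra, whose vertex operator is $\YY$ tensored with the product of $\C\{\Lambda\}$.

\begin{lemma}\label{untwisted}
Suppose that $M^G$ is embedded in $V\otimes\bar V$, factor by factor, as a $\phi$-stable subalgebra with the same Virasoro elements.
Let $F^0$ be the sum of the irreducible $M^G$-submodules of $F$ which are untwisted in both factors.
Then $F^0\cong F_\Lambda^K$ for some $\Lambda$ and some subgroup $K\subset G$ acting compatibly on $\C\{\Lambda\}$.
\end{lemma}
\begin{proof}
Write $F^0=M[\Omega]$.
By Theorem \ref{fusion}, $F^0$ is a subalgebra, and its vertex operator is $\YY$ tensored with a graded equivariant product on $\Omega$.
The vacuum gives a unit, and $\Omega_0^G=\C$.

Both $Y$ and $\YY$ satisfy \eqref{assoc}.
So the iterate of $\YY$, tensored with the associator $(\Omega\otimes\Omega)\otimes\Omega\to\Omega$, vanishes on $F^0$.
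By the uniqueness in Theorem \ref{fusion}, the coefficients of the inner operator $\YY\otimes{\rm id}$ span $M[\Omega\otimes\Omega]$.
Thus the outer operator is zero, and the same uniqueness shows that the associator is zero.
Comparing \eqref{skew} with the corresponding formula for $\YY$, we get $ab=e^{\pm\pi iB(v,w)}ba$ for $a\in\Omega_v$ and $b\in\Omega_w$.
In particular $\Omega_0$ is central.
It is finite dimensional because the weight spaces of $F$ are.

Let $\varepsilon:\Omega\to\Omega_0^G=\C$ be the invariant projection.
The bilinear form of $F$ is nondegenerate on $F^0$, so the pairing $\varepsilon(ab)$ is nondegenerate on $\Omega$.
The nilradical of $\Omega_0$ is a $G$-stable ideal killed by $\varepsilon$, and hence is zero.
Thus $\Omega_0$ is a product of copies of $\C$, which $G$ permutes transitively.

Let $e\in\Omega_0$ be a primitive idempotent and $K$ its stabilizer.
The algebra $e\Omega$ has degree zero part $\C e$.
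By nondegeneracy, each of its nonzero homogeneous elements is invertible.
So it is a twisted group algebra of a subgroup $\Lambda$ of $\R^2$.
The weights of $F$ show that $\Lambda$ is discrete and $Q(\Lambda)\subset\Z$.
Hence $e\Omega\cong\C\{\Lambda\}$, and multiplication by $e$ gives $F^0\cong F_\Lambda^K$.
\end{proof}

The case of a theory with a current is well known (cf. \cite{DVV}, \cite{Mo}).

\begin{proposition}\label{circlecase}
If $N(2,0)\neq0$, then $F\cong F_{\Lambda_R}$ and $Z=Z_R$ for some $R\geq1$.
\end{proposition}
\begin{proof}
By \eqref{chiral}, both $V_1$ and $\bar V_1$ are nonzero.
A nonzero $\phi$-fixed vector of weight one generates a copy of $M(1)$.
Its Virasoro element is that of $V$ or $\bar V$, because the difference has central charge zero and so has norm zero.
Lemma \ref{untwisted} with $G=1$ gives $F\cong F_\Lambda$, and then $\mu=\delta_\Lambda^\sym$.
By Proposition \ref{sum}, the density of $\mu$ with respect to $dv$ is $\sum c_R=1$.
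So $\Lambda$ is an even unimodular lattice, that is, some $\Lambda_R$.
The sign change of $y$ identifies $F_{\Lambda_R}$ with $F_{\Lambda_{1/R}}$.
\end{proof}

In the other cases we first identify a part of the chiral algebra.
Recall that $\Aut V_{A_1}=PSL_2(\C)$ and that $V_{A_1}=\bigoplus_{j\geq0}L(1,j^2)\otimes W_j$, where $W_j$ is the irreducible module of dimension $2j+1$ (\cite{DG}).
By \cite{Mc1}, the modules $L(1,j^2)$ generate a vertex tensor category equivalent to $\Rep PSL_2(\C)$.
By \cite{CMY}, an extension of $L(1,0)$ by such modules corresponds to a commutative algebra with a rational $PSL_2(\C)$-action.
If this algebra has only constant invariants and no nonzero proper invariant ideal, then it is $\C[PSL_2(\C)/H]$ for a reductive subgroup $H$ (\cite{Ma}).
Thus a simple extension of CFT type by the modules $L(1,j^2)$ is isomorphic to some $V_{A_1}^H$.
See \cite{CGG} for this approach to chiral algebras of central charge one.

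\begin{lemma}\label{chiralalgebra}
(1) If $Z$ is \eqref{orbifold} with $R\neq2$, then $N(4,0)=N(0,4)=1$, and both $V$ and $\bar V$ contain $M(1)^+$ as a $\phi$-stable subalgebra with the same Virasoro element.

(2) If $Z$ is \eqref{orbifold} with $R=2$, or \eqref{exceptional} with $n=3,4,5$, then $V\cong\bar V\cong V_{A_1}^H$ with $H=\Z_2\times\Z_2$, $A_4$, $S_4$, $A_5$ respectively.
\end{lemma}
\begin{proof}
The sum $V^{\deg}$ of all the Virasoro submodules of $V$ of the form $L(1,j^2)$ is a subalgebra, by the fusion rules for these modules (see \cite{DJ}).
The invariant form is nondegenerate on it, so it is simple.
Hence $V^{\deg}\cong V_{A_1}^H$, where $\dim W_j^H=N(2j,0)$ is given by \eqref{chiral}.

Since $W_1^H=0$, the group $H$ is not contained in a torus.
Among the remaining reductive subgroups, $\dim W_2^H=2$ for $\Z_2\times\Z_2$, and $\dim W_2^H=1$ for the larger dihedral groups and for the normalizer of a torus.
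For $A_4$, $S_4$ and $A_5$, the least $j>0$ with $W_j^H\neq0$ is $3$, $4$ and $6$.
For $PSL_2(\C)$ there is no such $j$.

In case (1), formula \eqref{chiral} gives $N(4,0)=1$.
So $H$ normalizes a torus, and $V^{\deg}\supset M(1)^+$.
This subalgebra is $\phi$-stable, since it is generated by the Virasoro element and the only line of primary vectors of weight $4$.
In case (2), formula \eqref{chiral} identifies $H$ as stated.
All the $R_i$ are integers in this case, so $m(x,0)=0$ unless $x\in2\Z$.
Hence the same is true of $N(x,0)$, and $V=V^{\deg}$.
The same arguments apply to $\bar V$.
\end{proof}

\begin{proposition}\label{orbifoldcase}
For $R\neq2$, any two theories with partition function \eqref{orbifold} are isomorphic.
\end{proposition}
\begin{proof}
We apply Lemma \ref{untwisted} with $G=\{\pm1\}^2$ and keep the notation of its proof.
Since $V_1=\bar V_1=0$, the group $K$ is either $G$ or $\langle\theta\rangle$, where $\theta=(-1,-1)$.

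We first exclude $K=G$.
Among the nine points of $\{0,\pm2\}^2$, all lie in $\Lambda_1$, five lie in $\Lambda_2$, and at least one lies in $\Lambda_R$.
So \eqref{telescope} gives $N(2,2)\geq\frac12(1+10-9)=1$.
Twisted modules have no integral weights, so $F^0_{1,1}\neq0$.
If $K=G$, then $\Lambda$ must contain a nonzero $v=(x,y)\in\{0,\pm2\}^2$, because $M^G$ has no vector of weight $(1,1)$.
By symmetry we may assume $x=\pm2$.
Let $g=(1,-1)$.
The number $B(v,gv)=\frac12(x^2+y^2)$ is even, so $e_v\,g(e_v)$ is fixed by $g$.
Its degree is $(\pm4,0)$.
Hence $F$ contains $M(1,4)\otimes M(1)^+$, which gives a second primary vector of weight $(4,0)$.
This contradicts Lemma \ref{chiralalgebra} (1).

Thus $K=\langle\theta\rangle$, and $F$ contains $M(1)^-\otimes M(1)^-$.
The product of this module with itself contains $\1$, so by \eqref{assoc} it annihilates no nonzero vector.
On a module which is twisted in exactly one factor, it would change $h-\bar h$ by $1/2$ modulo $\Z$, by Theorem \ref{fusion}.
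So no such module occurs, and $F=F^0\oplus F^1$ with $F^1=M^\theta[\Xi]$.
As in Lemma \ref{untwisted}, associativity makes $\Xi$ an equivariant $\Omega$-module.
The condition $h-\bar h\in\Z$ says that $\theta$ acts trivially on $\Xi$.
Therefore $F^1=(M^\theta)^K\otimes U$, where $U=e\Xi$ is a $\C\{\Lambda\}$-module on which $a$ and $\theta(a)$ act equally for every $a$.

Set $d=\dim U$ and $S=(\Lambda_2\cup\Lambda_{1/2})-\Lambda_1$.
The set $S$ consists of the points of $(\frac12+\Z)^2$ at which $Q$ is integral.
Taking characters, we find
\[
\mu=\frac12\delta_\Lambda^\sym+\frac12\sum_{a,b\in\Z}(-1)^{a+b}\delta_{(2a,2b)}+\frac d4\delta_S.
\]
The measure of \eqref{orbifold} is given by the same formula with $\Lambda=\Lambda_R$ and $d=2$.
Hence
\[
\delta_\Lambda^\sym+\frac{d-2}{2}\delta_S=\delta_{\Lambda_R}^\sym.
\]
Since $R\neq2$, the right side has no mass at $[1/2,2]\in S$, so $d\leq2$.
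The density of $\Lambda$ is at most one because $Q(\Lambda)\subset\Z$, so $d\geq2$.
Thus $d=2$ and $\Lambda$ is unimodular.
After a sign change of $y$, we have $\Lambda=\Lambda_R$.

Let $a,b\in\C\{\Lambda_R\}$ lie over the basis $[1/R,0],[0,R]$.
Then $ab=-ba$, and after rescaling $\theta(a)=a^{-1}$ and $\theta(b)=b^{-1}$.
This determines the algebra $F^0$.
On $U$ we have $a^2=b^2=1$, so $U$ is the two dimensional irreducible module of a Clifford algebra.
This determines $F^1$ as an $F^0$-module, and shows that its endomorphisms are scalars.
So its invariant bilinear form is unique up to a scalar, which can be absorbed by rescaling $F^1$.
Finally, the product $F^1\times F^0\to F^1$ is determined by \eqref{skew}, and then $F^1\times F^1\to F^0$ is determined by the invariance of the form.
\end{proof}

\section{Classification of theories; exceptional cases}\label{points}
In this section we treat the four cases of Lemma \ref{chiralalgebra} (2) and complete the classification.

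Let $H$ be one of these four groups and $V=V_{A_1}^H$.
By \cite{R}, $V$ is \textit{strongly rational}, that is, simple, self-contragredient, rational, $C_2$-cofinite and of CFT type.
So its module category $\CC$ is modular (\cite{H}).
Let $\DD$ be the fusion category of modules over the algebra $V_{A_1}$ in $\CC$.
By \cite{Mc2}, we have $\DD=\bigoplus_{g\in H}\DD_g$, where $\DD_g$ consists of the $g$-twisted $V_{A_1}$-modules, and $\CC$ is the $H$-equivariantization of $\DD$.
The summands of $V_{A_1}$ generate a copy of $\Rep H$ in $\CC$, and $V_{A_1}$ is its regular algebra.

Let $g$ be a rotation of order $n$ by the angle $2\pi\xi$, where $0\leq\xi\leq1/2$.
Choose the root $\alpha$ along its axis.
Then $\DD_g$ has the two simple objects $V_{A_1+\xi\alpha/2}$ and $V_{A_1+(\xi-1)\alpha/2}$.
Their weights lie in
\begin{align}\label{twistedweights}
\frac{\xi^2}4+\frac1n\Zpos\quad\hbox{and}\quad\frac{(1-\xi)^2}4+\frac1n\Zpos.
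\end{align}
Each $\DD_g$ has the same dimension $2$ as $\DD_1$, so all these objects are invertible.
They form a central extension $\Gamma$ of $H$ by $\Z_2$.

\begin{lemma}\label{auto}
Every braided autoequivalence $\Phi$ of $\CC$ which preserves twists is isomorphic to one induced by an automorphism of $V$.
\end{lemma}
\begin{proof}
By \eqref{twistedweights}, the simple objects of $\CC$ with integral weights are exactly those of $\Rep H$.
So $\Phi$ preserves $\Rep H$, and its regular algebra up to isomorphism.
Hence it induces a tensor autoequivalence $\Psi$ of $\DD$, which preserves $\DD_1$ and the set of weights modulo $\Z$ of each object.
The natural functor from $\CC$ to the Drinfeld center of $\DD$ is fully faithful (\cite{DMNO}), so $\Psi$ determines $\Phi$.
We are free to compose $\Psi$ with the action of the normalizer of $H$ in $\Aut V_{A_1}$, and it suffices to make $\Psi$ trivial in this way.

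The automorphism of $\Gamma$ given by $\Psi$ induces one of $H$.
If $H\neq A_5$, every automorphism of $H$ comes from its normalizer $S_4$.
An outer automorphism of $A_5$ exchanges $\xi=1/5$ and $\xi=2/5$.
It cannot occur, since the lowest weights $1/100,16/100$ are not congruent to $4/100,9/100$ modulo $1/5$.
So we may assume that $\Psi$ acts trivially on $H$.

Then $\Psi$ acts on $\Gamma$ by multiplication by a homomorphism $H\to\Z_2$.
This is trivial for $A_4$ and $A_5$.
For $S_4$, the sign character would exchange the two objects with $\xi=1/4$.
This is impossible because $1/64$ and $9/64$ are not congruent modulo $1/4$.
For $\Z_2\times\Z_2$, an element $h\neq1$ fixes the two objects in $\DD_h$.
It reverses the axes of the other two involutions, and so exchanges their modules $V_{A_1\pm\alpha/4}$.
Thus every homomorphism is realized by an element of $H$.
In all cases we may assume that $\Psi$ fixes every simple object.

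Such tensor autoequivalences are classified by $H^2(\Gamma,\C^\times)$.
For an involution $g$, the objects $V_{A_1\pm\alpha/4}$ are dual to each other and so have order $4$.
Hence $\Gamma$ has only one involution.
Its Sylow subgroups are therefore cyclic or generalized quaternion, and $H^2(\Gamma,\C^\times)=0$.
\end{proof}

\begin{proposition}\label{exceptionalcase}
In each case of Lemma \ref{chiralalgebra} (2), any two theories with the given partition function are isomorphic.
\end{proposition}
\begin{proof}
By \cite{Kon}, $F$ corresponds to a connected commutative Frobenius algebra with trivial twist in $\CC\boxtimes\CC^{\rm rev}$, and this algebra determines $F$.
By \eqref{twistedweights}, every irreducible $V$-module other than $V$ has positive lowest weight.
So the categorical dimensions are positive, the algebra is separable, and the modular transformation of characters gives
\[
Z(i/t)\sim\frac{\dim F}{\dim\CC}\,e^{\pi t/6}\qquad(t\to\infty),
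\]
where $\dim F$ is the categorical dimension.
Since $Z(i/t)=Z(it)\sim e^{\pi t/6}$, we have $\dim F=\dim\CC$.
That is, the algebra is Lagrangian.
It meets each of the two factors only in the unit object, because $V$ and $\bar V$ are the full chiral algebras.
By \cite[Section 3]{DNO}, such an algebra is obtained from the canonical Lagrangian algebra by applying a braided autoequivalence $\Phi$ to one factor.
Here $\Phi$ preserves twists since $h-\bar h\in\Z$.
By Lemma \ref{auto}, we can remove $\Phi$ by changing the identification of the chiral algebra with $V_{A_1}^H$.
\end{proof}

By Theorem \ref{spectra} and Propositions \ref{circlecase}, \ref{orbifoldcase} and \ref{exceptionalcase}, we get the main theorem.

\begin{theorem}\label{main}
Let $F$ be a unitary conformal field theory of central charge one in the sense of Definition \ref{deftheory}.
Then its partition function is one of \eqref{circle}, \eqref{orbifold} and \eqref{exceptional}.
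Two such theories with the same partition function are isomorphic.
\end{theorem}

The proofs also exhibit the chiral algebras.

\begin{corollary}
The chiral algebra of a theory is $M(1)$, $M(1)^+$, $V_L$ or $V_L^+$ for a rank one positive definite even lattice $L$, or $V_{A_1}^H$ with $H=A_4,S_4,A_5$.
In particular, it is never the Virasoro vertex operator algebra $L(1,0)$.
\end{corollary}

\section{Effective central charges close to one}\label{near}
In this section we prove that there is a gap above one among the effective central charges of strongly rational vertex operator algebras.
Unitarity is not assumed here.

Write $\tau=u+iv$.
Let $\Gamma(n)$ be a principal congruence subgroup with $4\,|\,n$.
For a function $g$ on $\HH$ which transforms under $\Gamma(n)$ like $\sum_{k\in\Z}q^{k^2}$, set
\[
\|g\|^2=\int_{\Gamma(n)\backslash\HH}|g|^2v^{-3/2}du\,dv,\qquad
\mathcal{E}(g)=4\int_{\Gamma(n)\backslash\HH}\Big|\frac{\partial g}{\partial\bar\tau}\Big|^2v^{1/2}du\,dv.
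\]
The self-adjoint operator $\Delta$ of the form $\mathcal{E}$ is the usual Laplacian of weight $1/2$ minus $3/16$.
Its kernel is the finite dimensional space $\mathcal{M}$ of holomorphic modular forms of weight $1/2$ for $\Gamma(n)$.
We use the following known bound.

\begin{theorem}\label{spectral}{\rm(\cite{W}, \cite{KS}; cf. \cite{GS})}
The spectrum of $\Delta$ is contained in $\{0\}\cup[\delta,\infty)$, where $\delta=1/16-(7/128)^2$.
\end{theorem}

Indeed, the continuous spectrum starts at $1/16$, and the elementary theta functions contribute only to the kernel.
Every other eigenvalue is $1/16+r^2$, where $2r$ is the spectral parameter of a Maass cusp form of weight zero for a congruence subgroup, by the Shimura correspondence \cite{W}.
By \cite{KS}, $|{\rm Im}\,2r|\leq7/64$.

\begin{proposition}\label{smallpoles}
Let $f$ be holomorphic on $\HH$ and transform as above.
Suppose that for every $\gamma\in SL_2(\Z)$, all the exponents of $q$ in the expansion of $f|_{1/2}\gamma$ are at least $-1/960$.
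Then $f\in\mathcal{M}$.
\end{proposition}
\begin{proof}
Let $\mathcal{M}'\supset\mathcal{M}$ be the space of all such $f$.
Set $t_1=21/1600$, so that $4\pi/960<t_1$.
In the Appendix we give a real Lipschitz function $\psi$ on $(0,\infty)$, equal to $1$ on $(0,t_1]$ and to $0$ for large $t$, such that
\begin{align}\label{negative}
\int_{t_0}^\infty\Big(\psi'(t)^2-\delta\frac{\psi(t)^2}{t^2}\Big)t^{1/2}e^t\,dt<0\qquad(0<t_0\leq t_1).
\end{align}

The regions $v>1$ at the different cusps are disjoint in $\Gamma(n)\backslash\HH$.
For $f\in\mathcal{M}'$, define $f^\flat$ by replacing, in each of these regions, each term $aq^{-\nu}$ with $\nu>0$ by $aq^{-\nu}\psi(4\pi\nu v)$.
Then $f^\flat$ is continuous and lies in the domain of $\mathcal{E}$.
The map $f\mapsto f^\flat$ is linear.

We compute $\mathcal{E}(f^\flat)-\delta\|f^\flat\|^2$.
In each cusp region, distinct Fourier terms are orthogonal for both forms.
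By the substitution $t=4\pi\nu v$, a modified term contributes a positive multiple of $|a|^2$ times the integral \eqref{negative} with $t_0=4\pi\nu$.
The other terms are holomorphic and contribute nothing to $\mathcal{E}$.
The same is true of the complement of the cusp regions, which contributes a positive amount to the norm if $f\neq0$.
Therefore
\[
\mathcal{E}(f^\flat)<\delta\|f^\flat\|^2\qquad(0\neq f\in\mathcal{M}').
\]
By Theorem \ref{spectral}, $f^\flat$ cannot be orthogonal to $\mathcal{M}$.
So the orthogonal projection of $f^\flat$ defines an injective linear map $\mathcal{M}'\to\mathcal{M}$.
Since $\mathcal{M}$ is finite dimensional, $\mathcal{M}'=\mathcal{M}$.
\end{proof}

The \textit{effective central charge} of a strongly rational vertex operator algebra of central charge $c$ is $\tilde c=c-24h_{\min}$, where $h_{\min}$ is the least of the lowest weights of its irreducible modules.

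\begin{theorem}\label{gap}
There is no strongly rational vertex operator algebra with $1<\tilde c\leq41/40$.
\end{theorem}
\begin{proof}
Suppose that $\tilde c\leq41/40$.
The span of the irreducible characters is stable under $SL_2(\Z)$ (\cite{Z}), and it is fixed pointwise by a congruence subgroup (\cite{DLN}).
Let $\chi$ be the character of an irreducible module of lowest weight $h_{\min}$.
Then $f=\eta\chi$ transforms with weight $1/2$ under some $\Gamma(n)$.
All the exponents of all the $f|_{1/2}\gamma$ are at least $(1-\tilde c)/24\geq-1/960$.
By Proposition \ref{smallpoles}, $f$ is holomorphic at infinity.
Its leading exponent is $(1-\tilde c)/24$, so $\tilde c\leq1$.
\end{proof}

Together with the classification for $c=\tilde c=1$ (see \cite{X2}), this gives:

\begin{corollary}
A strongly rational vertex operator algebra with $1\leq c=\tilde c\leq41/40$ is isomorphic to $V_L$ or $V_L^+$ for a rank one lattice $L$, or to $V_{A_1}^H$ with $H=A_4,S_4,A_5$.
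\end{corollary}

\begin{remark}
The constant $41/40$ is not optimal, and we have not determined the best one.
It cannot be raised to $16/15$, which is the effective central charge $2/5+2/3$ of the tensor product of the $(2,5)$ and $(2,9)$ Virasoro minimal models.
\end{remark}

\section{Appendix}
In this section we construct the function $\psi$ in \eqref{negative}.
Set $T=256\,t_1=84/25$ and $w(t)=(T/t)^{1/4}-1$, so that $w(t_1)=3$ and $w(T)=0$.
Let $\psi=1$ on $(0,t_1]$ and $\psi=0$ on $[T,\infty)$.
On $[t_1,T]$ let $\psi=Ce^{-t/2}t^{1/4}w$, where $C$ is chosen so that $\psi(t_1)=1$.

The integrand of \eqref{negative} is negative on $(0,t_1)$, so it suffices to treat $t_0=t_1$.
Write $\dot w=t\,w'$.
After division by $C^2$ and an integration by parts, the integral becomes
\begin{align*}
&\int_{t_1}^T\Big(\Big(\dot w+\Big(\frac14-\frac t2\Big)w\Big)^2-\delta w^2\Big)\frac{dt}t\\
&\qquad=\int_{t_1}^T\Big(\dot w^2+\Big(\Big(\frac7{128}\Big)^2+\frac t4+\frac{t^2}4\Big)w^2\Big)\frac{dt}t-9\Big(\frac14-\frac{t_1}2\Big).
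\end{align*}
By the substitution $t=T\xi^4$, this is equal to
\[
\frac{15}8+\Big(\frac7{128}\Big)^2(6+4\log4)+\frac{63}{1024}T+T^2\int_{1/4}^1\xi^5(1-\xi)^2d\xi-9\Big(\frac14-\frac{t_1}2\Big).
\]
The last integral is less than $\int_0^1\xi^5(1-\xi)^2d\xi=1/168$.
Hence the whole expression is less than
\[
1.875+0.0346+0.2068+0.0672-2.1909<0.
\]

\end{document}
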